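# Isocrystals on simply connected varieties are constant

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove de Jong's conjecture: on a simply connected smooth projective variety over an algebraically closed field of characteristic $p>0$, every isocrystal is constant. The main step is a periodic point theorem. For a curve over a finite field, every nonempty Frobenius-stable closed analytic subset of the moduli space of isocrystals contains an $F$-isocrystal. We deduce this from the properness of the $p$-curvature Hitchin morphism by a trace argument on coherent cohomology.

## 1. Introduction

By theorems of Malcev and Grothendieck, a smooth projective complex variety with trivial étale fundamental group carries no nontrivial flat connection. In characteristic $p$, the analogue for stratified bundles was conjectured by Gieseker and proved by Esnault and Mehta [EM]. In 2010 de Jong conjectured the $p$-adic analogue [ES1, Conj. 2.1]: *if $\pi_1^{\text{ét}}(X)=1$, then every isocrystal on $X$ is constant.*

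The following cases were known.

* Esnault and Shiho [ES1] treated successive extensions of rank one convergent isocrystals. They also treated convergent isocrystals under an upper bound on the maximal slope of $\Omega^1_X$.
* In [ES2] they treated isocrystals whose irreducible constituents have locally free lattices, under such a slope bound, and Gauss–Manin isocrystals.
* Shiho [Sh] treated liftable varieties under stability assumptions.
* For $F$-isocrystals over a finite field, the statement follows from the existence of $\ell$-adic companions [AE], [Ke, §4.2].

We prove the conjecture in full, and rank by rank.

**Theorem A.** *Let $X$ be a smooth connected projective variety over an algebraically closed field of characteristic $p>0$. Let $\ell\ne p$ be a prime and $r\ge1$. Suppose that every continuous homomorphism $\pi_1^{\text{ét}}(X)\to \mathrm{GL}_r(\overline{\mathbb Q}_\ell)$ is trivial. Then every isocrystal of rank at most $r$ on $X$ is constant. In particular, de Jong's conjecture holds.*

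We assume neither convergence, nor a Frobenius structure, nor a locally free lattice, nor a lifting of $X$, and $p$ is arbitrary. By Galois descent it follows that, when $\pi_1^{\text{ét}}(X)$ is finite, isocrystals on $X$ are the same as representations of this group.

The proof produces isocrystals with a Frobenius structure out of isocrystals without one. Deligne [De] proposed studying $F$-isocrystals as periodic points of Frobenius on an analytic open subset of the de Rham moduli space. Oh and Shimizu [OS] constructed the corresponding stacks for liftable varieties. We prove the following existence theorem. It is a $p$-adic counterpart of Simpson's theorem that every local system deforms to a variation of Hodge structure.

**Theorem B.** *Let $C$ be a smooth projective geometrically connected curve over $\mathbb F_q$ with a rational point. Let $M$ be the rigid analytic moduli space of rank $r$ isocrystals on $C$, defined in §3. Then every nonempty closed analytic subset of $M$ stable under Frobenius pullback contains a semisimple isocrystal $E$ with $F^{n*}E\cong E$ for some $n\geq1$.*

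The plan of finding a periodic point on a moduli space goes back to [EM], where Hrushovski's theorem supplies the point. Here the space is analytic and of characteristic zero, and Frobenius need not extend to its integral model. We use instead the periodic point theorem of §2, and deduce Theorem B in §3. In §§4–5 we show that the isocrystals on a surface form a closed analytic subset of the moduli space of a suitable curve. Theorem A is proved in §6.

### Conventions

For a perfect field $k$, put $W=W(k)$ and $K=W[1/p]$. Crystals are finitely presented. *Isocrystals* are the objects of their isogeny category, and a *lattice* is a $p$-torsion-free crystal. Convergent isocrystals form a full subcategory. On a smooth connected variety, isocrystals form a Tannakian category, and a subobject is determined by its fibre at one point. See [BO], [ES1].

For a finite extension $L/K$, an *$L$-isocrystal* is an isocrystal with a $K$-linear action of $L$. Its rank is taken over $L$, and its lattices are $O_L$-stable. If $k=\mathbb F_q$, then $F$ denotes the $q$-power Frobenius, so $F^*$ is $L$-linear.

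### Results used

**(I) Moduli of connections** ([Si], [La, Theorems 1.1 and 5.2]). For a smooth projective family over a noetherian base, the stack of Gieseker semistable sheaves with integrable connection and fixed Hilbert polynomial has the form $[Q/\mathrm{GL}_N]$. The GIT quotient of $Q$ is quasi-projective. In characteristic $p$ and rank $r$, the characteristic polynomial of the $p$-curvature defines a morphism from this stack to
$$\mathbb A_X=\bigoplus_{i=1}^r H^0(X,\operatorname{Sym}^iF_{\rm abs}^*\Omega^1_X),$$
and this morphism is universally closed.

**(II) Invariant theory** ([FK], [vdK]). Let $G=\mathrm{GL}_N$ act on a finitely generated algebra $A$ over a noetherian ring. Then $A^G$ is finitely generated. For a finite $A$-module $V$ with compatible action, every $H^i(G,V)$ is a finite $A^G$-module. Every invariant of an equivariant quotient ring of $A$ has a power that lifts to $A^G$.

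**(III) Chern classes** ([Bh, Theorem 5.6]). The crystalline Chern classes of a perfect complex underlying a crystal on a smooth variety vanish. So by Riemann–Roch, if $X$ is projective, the reduction of a lattice of rank $r$ has Hilbert polynomial $rP_X$, where $P_X$ is the Hilbert polynomial of $\mathcal O_X$.

**(IV) Companions** ([Ab], [AE, Theorem 4.2], [Ke]). On a smooth proper variety over a finite field, an isocrystal with Frobenius structure is an overconvergent $F$-isocrystal. An irreducible $\overline{\mathbb Q}_p$-$F$-isocrystal has, after a constant twist, an irreducible lisse $\overline{\mathbb Q}_\ell$-companion of the same rank. Semisimple $F$-isocrystals are determined by their Frobenius characteristic polynomials at closed points.

We also use Serre's theory of compact operators [Se] and Hall's form of Artin's criterion [Ha], recalled where needed.

## 2. A periodic point theorem

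In this section $K$ is any finite extension of $\mathbb Q_p$, and $Z$ is a nonempty quasi-compact separated rigid space over $K$. Call a morphism $F:Z\to Z$ *inner* if there are finitely many pairs of affinoid opens $V_i'\Subset V_i$ in $Z$ such that $F$ factors through $\bigcup V_i'$. Here $\Subset$ is relative compactness in the sense of Kiehl. Iterates of an inner morphism are inner.

**Theorem 2.1.** *Let $F$ be inner. Let $\mathcal L$ be a line bundle generated by sections $x_0,\dots,x_a$ that define an injection $Z(\overline K)\to\mathbb P^a(\overline K)$. Suppose that for some integer $q\ge2$,*
$$H^b(Z,\mathcal L^i\otimes F^{n*}\mathcal L^j)=0\qquad\text{whenever } b,n\ge1,\ i,j\in\mathbb Z,\ i+jq^n>0. \tag{V}$$
*Then $F$ has a periodic point in $Z(\overline K)$.*

For polarized endomorphisms of projective varieties, periodic points were studied by Fakhruddin [Fa] using Hrushovski's theorem. Our argument is in the spirit of the Atiyah–Bott formula, but uses only the cyclicity of the trace.

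For a vector bundle $\mathcal G$ on $Z$, the Čech complex of a finite affinoid cover is a bounded complex of Banach spaces. Closed subspaces of $K$-Banach spaces are complemented [Se]. Hence a continuous quasi-isomorphism of such complexes is a continuous homotopy equivalence. In particular, $H^b(\mathcal G)=H^b(Z,\mathcal G)$ has a canonical topology. Let $\overline H^b(\mathcal G)$ be its largest Hausdorff quotient, a Banach space.

**Lemma 2.2.** *Let $F$ be inner, let $\phi:F^*\mathcal G\to\mathcal G'$ be a map of vector bundles, and put $T=\phi\circ F^*$.*

1. *The operator $T:\overline H^b(\mathcal G)\to\overline H^b(\mathcal G')$ is compact.*
2. *If $\mathcal G'=\mathcal G$ and $\operatorname{tr}(T^n\mid\overline H^b(\mathcal G))=0$ for all $n\ge1$, then $1-T$ is bijective on $H^b(\mathcal G)$.*

*Proof.* Pullback by $F$ factors through restriction from the Čech complex of $(V_i)$ to that of $(V_i')$. This restriction is compact. So $T$ is represented by a compact chain map, which proves (1).

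In (2), Riesz theory [Se] splits the Čech complex into $T$-stable closed subcomplexes $C_1\oplus C_2$. Here $C_1$ is finite-dimensional, $1-T$ is nilpotent on $C_1$, and $1-T$ is invertible on $C_2$. Thus $H^b(C_1)$ is a direct summand of $\overline H^b(\mathcal G)$. On $\overline H^b(\mathcal G)$ we have
$$\det(1-zT)=\exp\Big(-\sum_{n\geq1} \operatorname{tr}(T^n)z^n/n\Big)=1,$$
so $1-T$ is invertible there. Hence $H^b(C_1)=0$. ∎

*Proof of Theorem 2.1.* Suppose there is no periodic point. Replacing $F$ by an iterate, we may assume $q>a+1$. Choose $d$ such that $Z$ is covered by $d+1$ affinoids, and choose $m>3(d+1)$. Put $\mathcal L_n=F^{n*}\mathcal L$.

*Step 1. Let $n\ge1$, $l\ge m$ and $s\in H^0(\mathcal L_n^l\otimes\mathcal L^{-l})$. Then $s\,F^{n*}$ has trace zero on every $\overline H^b(\mathcal L^{-l})$.*

Since $F^n$ has no fixed point, the sections
$$\delta_{\alpha\beta}=x_\alpha\,F^{n*}x_\beta-x_\beta\,F^{n*}x_\alpha$$
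of $\mathcal A=\mathcal L\otimes\mathcal L_n$ have no common zero. So their Koszul complex is exact. Put $\mathcal B=\mathcal L_n^l\otimes\mathcal L^{-l}$. For $1\le j\le d$ we have
$$(l-j-1)q^n-(l+j+1)\ge l-3(j+1)>0.$$
Thus $H^j(\mathcal B\otimes\mathcal A^{-j-1})=0$ by (V). The same holds trivially for $j>d$. The Koszul complex therefore lets us write
$$s=\sum c_{\alpha\beta}\delta_{\alpha\beta},\qquad c_{\alpha\beta}\in H^0(\mathcal L_n^{l-1}\otimes\mathcal L^{-l-1}).$$

Fix $\alpha,\beta$, and consider the compact operator
$$U=c_{\alpha\beta}F^{n*}:\overline H^b(\mathcal L^{-l+1})\to\overline H^b(\mathcal L^{-l-1}).$$
On $\overline H^b(\mathcal L^{-l})$ we have
$$c_{\alpha\beta}\delta_{\alpha\beta}F^{n*}=x_\alpha\circ U\circ x_\beta-x_\beta\circ U\circ x_\alpha.$$
By cyclicity, both terms have the same trace as $x_\alpha x_\beta\circ U$ on $\overline H^b(\mathcal L^{-l+1})$. This proves Step 1.

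*Step 2.* Consider the exact Koszul complex of $x_0^m,\dots,x_a^m$:
$$0\to P_{a+1}\to\dots\to P_1\to P_0=\mathcal O_Z\to0.$$
Each $P_i$ is a sum of copies of $\mathcal L^{-im}$. Put $S_0=\mathcal O_Z$ and $S_i=\ker(P_i\to P_{i-1})$ for $i\geq1$.

Since $q>a+1$, condition (V) gives $\operatorname{Ext}^{>0}(F^*P_i,P_j)=0$ for all $i\ge1$ and all $j$. The bundle $S_i$ has a finite left resolution by the $P_j$, so $\operatorname{Ext}^1(F^*P_i,S_i)=0$. By induction, the identity of $\mathcal O_Z$ extends to a chain map $\phi:F^*P_\bullet\to P_\bullet$.

Put $T_i=\phi_iF^*$. For $i\ge1$, the operator $T_i^n$ is a matrix whose entries are of the kind treated in Step 1, with $l=im$. Its trace on $\overline H^b(P_i)$ is therefore zero. By Lemma 2.2, $1-T_i$ is bijective on every $H^b(P_i)$.

Apply the five lemma to the cohomology sequences of $0\to S_i\to P_i\to S_{i-1}\to0$, starting from $S_{a+1}=0$. It follows that $1-F^*$ is bijective on $H^0(\mathcal O_Z)$. This is absurd, because $F^*1=1\ne0$. ∎

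## 3. Isocrystals on a curve

Let $k=\mathbb F_q$, and let $C$ be as in Theorem B, of genus $g$. Choose a smooth projective lift $\mathcal C/W$ and a point $x\in\mathcal C(W)$. Crystals on $C$ are coherent sheaves with connection on $\mathcal C$ whose reduction has nilpotent $p$-curvature. So $L$-isocrystals form a full subcategory of the connections on $\mathcal C_L$, closed under subquotients.

### 3.1. The moduli space

Take the parameter scheme of (I) for semistable connections of rank $r$ and degree zero on $\mathcal C/W$. Let $\mathcal Q$ be the schematic closure of its generic fibre, and put $G=\mathrm{GL}_N$ and $\mathcal M=\mathcal Q/\!/G$. In characteristic zero every connection is semistable of degree zero. So $\mathcal M(\overline K)$ is the set of semisimple connections of rank $r$. We write $[E]$ for the point given by the semisimplification of $E$.

For a family $V$ of vector bundles on $\mathcal C$, put
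$$\lambda(V)=(\det R\Gamma(V))^{-1}\otimes(\det V_x)^{1-g}.$$
Polarize $\mathcal C$ by a multiple of $x$, and let $P$ be the Hilbert polynomial. The polarization in the GIT construction corresponds to
$$(\det R\Gamma(V(m)))^{P(n)}\otimes(\det R\Gamma(V(n)))^{-P(m)},\qquad m\gg n\gg0.$$
This is a positive power of $\lambda(V)$, since $\det R\Gamma(V(jx))\cong\det R\Gamma(V)\otimes(\det V_x)^j$. Hence some $\lambda^c$, with $c>0$, descends to a very ample line bundle $\mathcal L$ on $\mathcal M$.

Linear coordinates on $\mathbb A_C$ give invariant functions on $\mathcal Q_k$. By (II) and the flatness of $\mathcal Q$, suitable powers $\eta_1,\dots,\eta_s$ of them descend to $\mathcal M_k$. We write $\tilde\eta_i$ for local lifts to characteristic zero.

The locus $M_0=\{\eta=0\}\subset\mathcal M_k$ is **projective**. Indeed, it is quasi-projective, and by (I) it is the image of a universally closed stack. Let $\mathfrak M$ and $\mathfrak Q$ be the completions of $\mathcal M$ and $\mathcal Q$ along $M_0$ and its preimage. Define $M$ to be the generic fibre of $\mathfrak M$.

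**Lemma 3.1.** *Let $\mathcal E$ be an $O_L$-flat coherent model of a connection $E$ on $\mathcal C_L$. The characteristic polynomial of the $p$-curvature of $\mathcal E/p$, computed at the generic point of $C$, depends only on $E$. Moreover, $M(\overline K)$ is the set of semisimple rank $r$ isocrystals with coefficients in $\overline K$.*

*Proof.* The local ring of $\mathcal C_{O_L}$ at the generic point of its special fibre is a discrete valuation ring with uniformizer in $O_L$. Over this ring, two models have bases that differ by a constant diagonal matrix. Let $\partial=d/dt$ for an étale coordinate $t$. The two matrices giving the values of $\nabla_\partial^p$ on these bases are conjugate, and modulo $p$ they are the $p$-curvatures. This proves the first claim.

Every point of $M$ lifts to $\mathfrak Q$ after a finite extension, by semistable reduction in GIT. So it comes from an isocrystal. Conversely, an isocrystal $E$ has a model with semistable reduction by Langton's theorem [La, Theorem 5.1]. By the first claim this reduction is nilpotent, so $[E]\in M$. ∎

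Thus $\eta([E])\in(O_L/p)^s$ can be computed from any lattice of $E$. Frobenius pullback induces a self-map $F$ of $M(\overline K)$. A Frobenius pullback has zero $p$-curvature modulo $p$, so
$$\eta([F^*E])=0\quad\text{in }(O_L/p)^s. \tag{3.1}$$

### 3.2. Frobenius and the polarization

**Proposition 3.2.** *The map $F$ is an analytic endomorphism of $M_{\rm red}$. After replacing $\mathcal L$ by a positive power, there are line bundles $\mathcal L_n$ on $\mathfrak M$, for all $n\ge1$, such that*
$$\mathcal L_n/p\cong\mathcal L^{q^n}/p,\qquad \mathcal L_n|_{M_{\rm red}}\cong F^{n*}\mathcal L.$$

*Proof.* Let $\pi:\mathfrak X=[\mathfrak Q/G]\to\mathfrak M$ be the natural map. We first claim that
$$\pi_*\mathcal O=\mathcal O,\qquad p^eR^1\pi_*\mathcal O=0\quad\text{for some }e. \tag{3.2}$$
Let $\operatorname{Spec}A\subset\mathcal Q$ be the preimage of an affine open $\operatorname{Spec}A^G\subset\mathcal M$. The complex $A\otimes W[G^\bullet]$ has finite cohomology modules over $A^G$, by (II). Its terms are noetherian rings, so its termwise $(p,\tilde\eta)$-adic completion is its derived completion. The cohomology of the completion is therefore the completion of the cohomology [St, Tag 0A06]. Finally, $H^1(G,A)$ is finite over $A^G$ and vanishes after inverting $p$. This proves (3.2).

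Let $V$ be the universal connection over $\mathfrak X$. It is nilpotent modulo every ideal of definition, so it is a family of crystals. Hence $F^{n*}V$ is a family of vector bundles with connection over $\mathfrak X$. Modulo $p$, its underlying bundle is the ordinary pullback of $V$.

Comparing ranks and Euler characteristics gives
$$[F^n_*\mathcal O_C]\equiv q^n[\mathcal O_C]+(q^n-1)(g-1)[\mathcal O_x]$$
in $K_0(C)$, modulo the finite subgroup $\operatorname{Pic}^0(C)$. Let $c_0$ be the order of that subgroup. The projection formula and the equality $F(x)=x$ in $C$ give a functorial isomorphism modulo $p$:
$$\lambda(F^{n*}V)^{c_0}\cong\lambda(V)^{c_0q^n}.$$

So the line bundle $\mathcal N_n=\lambda(F^{n*}V)^{c_0}\otimes\lambda(V)^{-c_0q^n}$ comes from $H^1(\mathfrak X,1+p\mathcal O)$. Its $p$-th power comes from $H^1(\mathfrak X,1+p^2\mathcal O)$. The map $p^{-2}\log$ identifies $1+p^2\mathcal O$ with $\mathcal O$. By (3.2), $\mathcal N_n^{p^{e+1}}$ therefore comes from $H^1(\mathfrak M,1+p^2\mathcal O)$.

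Replace $\mathcal L$ by its $c_0p^{e+1}$-th power, and change $c$ accordingly. This exponent does not depend on $n$. Then $\lambda(F^{n*}V)^c$ descends to a line bundle $\mathcal L_n$ on $\mathfrak M$ with the required reduction.

Let $x_0,\dots,x_a\in H^0(\mathcal M,\mathcal L)$ define an immersion. Over the completion $\widehat A$ of a ring $A$ as above, $F^{n*}V$ is algebraizable by Grothendieck's existence theorem. It defines a classifying map $\operatorname{Spec}\widehat A[1/p]\to\mathcal M_K$. The pullbacks of the $x_\alpha$ are sections of $\lambda(F^{n*}V)^c[1/p]$, and they are $G$-invariant by functoriality. By (3.2) they descend and glue to sections of $\mathcal L_n$ on $M$.

At a point $[E]$, these sections give the homogeneous coordinates of $[F^{n*}E]$. So they generate $\mathcal L_n$ on $M$ and define a morphism $F_n:M_{\rm red}\to M_{\rm red}$ with $F_n^*\mathcal L\cong\mathcal L_n$. The morphisms $F_n$ and $F_1^n$ agree on $\overline K$-points, hence are equal. ∎

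### 3.3. Proof of Theorem B

Put $O=W[\varpi]$ with $\varpi^2=p$. Let $B$ be a noetherian adic $W$-algebra with elements $\eta_i\in B/p$, such that $(p,\tilde\eta)$ is an ideal of definition and $B/(p,\tilde\eta)$ is of finite type over $k$. Define $B^\circ$ to be the $p$-adic completion of
$$(B\otimes_WO)[u_1,\dots,u_s]/(\varpi u_i-\tilde\eta_i),$$
modulo $p$-torsion. It is flat and topologically of finite type over $O$. Neither $B^\circ$ nor the classes of the $u_i$ modulo $\varpi$ depend on the lifts $\tilde\eta_i$. The construction commutes with completed flat adic base change.

Applying it to $\mathfrak M$ gives a formal model $\mathfrak M^\circ$ of the quasi-compact open subset
$$M^\circ=\{|\tilde\eta_i|\le|\varpi|\text{ for all }i\}\subset M\otimes K(\varpi).$$
The special fibre of $\mathfrak M^\circ$ is closed in $M_0\times\mathbb A^s$. By (3.1), $F(M)\subset M^\circ$.

**Theorem 3.3.** *Every nonempty closed analytic subset $Z\subset M^\circ$ with $F(Z)\subset Z$ contains a periodic point of $F$.*

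*Proof.* Give $Z$ its reduced structure. We check the hypotheses of Theorem 2.1.

Let $\overline{\mathcal M}$ be a projective closure of $\mathcal M$. Since $M_0$ is proper, it is closed in $\overline{\mathcal M}_k$. Its tube $M$ is therefore open in the Berkovich space of $\overline{\mathcal M}_K$. The same is true of
$$\Omega=\{\max_i(|p|,|\tilde\eta_i|)<|\varpi|\}\subset M^\circ.$$
In particular $\Omega$ has no boundary, so each of its points has affinoid neighbourhoods $V'\Subset V\subset\Omega$. By (3.1), the compact set $F(Z)$ lies in $\Omega$. Intersecting finitely many such pairs with $Z$ shows that $F|_Z$ is inner.

Let $\mathfrak Z$ be the flat closure of $Z$ in $\mathfrak M^\circ$. Its special fibre is projective over $\mathbb A^s$, and $\mathcal L$ is ample on it. After replacing $\mathcal L$ and the $\mathcal L_n$ by a common power, Serre vanishing gives $H^b(\mathfrak Z_k,\mathcal L^t)=0$ for all $b,t\geq1$.

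The line bundle $\mathcal L^i\otimes\mathcal L_n^j$ on $\mathfrak Z$ reduces to $\mathcal L^{i+jq^n}$. If $i+jq^n>0$, it thus has no higher cohomology, by $\varpi$-adic completeness. Inverting $p$ gives (V). ∎

Theorem B follows by intersecting with $M^\circ$. Indeed, suppose $E$ is semisimple and $[F^{n*}E]=[E]$. Comparing lengths shows that each simple summand of $E$ has simple pullback. So $F^{n*}E\cong E$.

## 4. Three lemmas on isocrystals

The first lemma is due to Ogus [Og]. We include a proof.

**Lemma 4.1.** *For an isocrystal $E$ on a smooth variety over $\mathbb F_q$, the map $H^0(E)\to H^0(F^*E)$ is bijective.*

*Proof.* The claim is local, and it suffices to treat the relative $p$-Frobenius $\Phi$. With invertible étale coordinates, $t_i\mapsto t_i^p$ gives a lift $\phi:\mathfrak U\to\mathfrak U'$ of $\Phi$ which is a torsor under a power of $\mu_p$.

Extend scalars to $W[\zeta_p]$. The ideal $(\zeta_p-1)$ has divided powers, and the deck transformations of $\phi$ are congruent to the identity modulo this ideal. Their action on $\phi^*E$ is therefore given by the transition maps of the crystal $\Phi^*E$. So a global section of $\Phi^*E$ is invariant. After inverting $p$ it descends uniquely along $\phi$, and the descended section is horizontal. ∎

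For convergent isocrystals, a Lefschetz theorem was proved by Lazda and Pál [LP]. We borrow their idea of lifting a family of curves.

**Lemma 4.2.** *Let $X$ be a smooth projective geometrically connected variety of dimension $d\ge2$ over a perfect field. Let $C\subset X$ be a smooth curve cut out by $d-1$ forms of the same degree $m\ge3$. Then every subisocrystal $E'\subset E|_C$ extends uniquely to a subisocrystal of $E$. Hence restriction to $C$ is fully faithful and preserves irreducibility, also for $L$-isocrystals.*

*Proof.* Uniqueness is clear from fibres. It allows us to enlarge $k$ finitely, and it shows that $L$-actions are respected. Full faithfulness follows by extending graphs of morphisms. It remains to prove existence.

Fix distinct rational points $x,z\in C$. Let $\Pi$ be the vector space of $(d-1)$-tuples of forms of degree $m$ vanishing at $x$, and let $b\in\Pi$ be the tuple defining $C$. Let $B\subset\Pi$ be an affine open containing $b$ over which the universal complete intersection $Y_B\to B$ is a smooth curve. The point $x$ gives a section $e$.

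*Step 1. $E'$ extends from the fibre over $b$ to a subisocrystal of $E|_{Y_B}$.*

Lift $B$ to a smooth formal scheme $\operatorname{Spf}R$, and lift $b$ to a $W$-point. Deformations of pointed curves over an affine base are unobstructed. So $(Y_B,e)$ lifts to a smooth projective pointed curve over $\operatorname{Spec}R$. Let $Y$ be its base change to $R_K=R[1/p]$. By Grothendieck's existence theorem, $E$ gives a vector bundle $V$ on $Y$ with an integrable connection, including the continuous derivations of the base. Moreover $e^*V=E_x\otimes R_K$, with the trivial connection.

Consider the functor of subbundles of $V$ that are stable under the connection relative to $R_K$ and restrict to the constant subspace $E'_x$ along $e$. In characteristic zero, quotients of connections are locally free of degree zero. So this functor is a closed subscheme $P$ of a Quot scheme, and is proper over $R_K$. A horizontal subbundle is determined by its restriction to $e$. So $P\to\operatorname{Spec}R_K$ is a monomorphism, hence a closed immersion.

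By formal parallel transport, $E'$ extends to a subbundle on the formal neighbourhood of $Y_b$, stable under the full connection. Its restriction to $e$ is constant. Thus $P$ contains every infinitesimal neighbourhood of $b$. As $R_K$ is a noetherian domain, $P=\operatorname{Spec}R_K$. The resulting subbundle is stable under the full connection, because its second fundamental form vanishes on the formal neighbourhood of $Y_b$. This proves Step 1.

*Step 2.* Let $y\ne x,z$ be a closed point of $X$, which we may assume rational. By Bertini's theorem, some $b'\in\Pi$ defines a smooth curve through $y$. Choose $B$ to contain both $b$ and $b'$.

The incidence variety $\{(H,w)\in\Pi\times(X\setminus x):H(w)=0\}$ is a vector bundle over $X\setminus x$. On an affine open containing $y$ and $z$, choose a section with values $b'$ at $y$ and $b$ at $z$. On a smaller open $U_y\ni y,z$, this section lands in $Y_B$. Pulling back the result of Step 1 gives a subisocrystal of $E|_{U_y}$ with fibre $E'_z$ at $z$.

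Finitely many $U_y$ cover $X\setminus x$. Repeat the construction with another choice of $x$ and the same $z$ to cover $X$. All the subisocrystals obtained have the same fibre at $z$. So they glue, and the result restricts to $E'$. ∎

The next lemma is proved for slope semistability in [ES1].

**Lemma 4.3.** *An $L$-isocrystal of rank $r$ on a smooth projective variety has a lattice $\mathcal E$ whose reduction modulo a uniformizer $\pi$ of $L$ is a torsion-free Gieseker semistable connection with Hilbert polynomial $rP_X$.*

*Proof.* The Hilbert polynomial is given by (III). The double dual of any lattice has torsion-free reduction. Starting from it, apply Langton's modifications as in the proof of [HL, Theorem 2.B.1], using subsheaves stable under the connection. Each step replaces a lattice by the kernel of its map to a destabilizing quotient of its reduction, so it takes place within crystals.

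That proof shows the following. If the process fails to terminate, then some lattice has compatible quotients $Q_n$, flat over $O_L/\pi^n$, whose common reduction is a nonzero torsion-free sheaf with reduced Hilbert polynomial different from that of $\mathcal O_X$. But then $\varprojlim Q_n$ is a lattice, contradicting (III). ∎

## 5. Crystals on a surface

### 5.1. The formal moduli stack

Let $\Lambda$ be the $p$-adic completion of a smooth $\mathbb Z_p$-algebra. Let $X\to\operatorname{Spec}\Lambda/p$ be a smooth projective family of geometrically connected surfaces. We do not assume that $X$ lifts.

Let $A$ be a $\Lambda$-algebra in which $p$ is nilpotent. A *family over $A$* is a crystal on $(X_{A/p}/A)$ whose values on local smooth lifts of $X$ are finitely presented and $A$-flat. If $pA=0$, this is a flat family of sheaves with nilpotent integrable connection.

**Lemma 5.1.** *For families $\mathcal E,\mathcal E'$ over a noetherian ring $A$, there is a perfect complex $P(\mathcal E,\mathcal E')$ of $A$-modules with the following properties. Write $\operatorname{Ext}^i(\mathcal E,\mathcal E'\otimes J)=H^i(P(\mathcal E,\mathcal E')\otimes^{\mathbf L}J)$ for an $A$-module $J$.*

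1. *$\operatorname{Ext}^i$ vanishes for $i<0$, and $\operatorname{Ext}^0=\operatorname{Hom}$. The complex $P(\mathcal O,\mathcal E')$ computes crystalline cohomology, compatibly with base change.*
2. *For a square-zero extension $A'\to A$ with kernel $J$, there is a functorial obstruction in $\operatorname{Ext}^2(\mathcal E,\mathcal E\otimes J)$ to lifting $\mathcal E$. If it vanishes, the lifts form a torsor under $\operatorname{Ext}^1$, with automorphism group $\operatorname{Ext}^0$.*

*Proof.* Embed $X_{A/p}$ in a projective space $\mathbb P$ over $A$, with divided power envelope $D$. Let $\mathcal D$ denote crystalline differential operators over $A$, and put $\mathcal R=\mathcal O_D\otimes_{\mathcal O_{\mathbb P}}\mathcal D_{\mathbb P}$. This sheaf of rings is $A$-flat and commutes with base change. Crystals are the quasi-coherent $\mathcal R$-modules with quasi-nilpotent connection [BO, Theorem 6.6]. Put $P(\mathcal E,\mathcal E')=R\operatorname{Hom}_{\mathcal R}(\mathcal E,\mathcal E')$.

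Locally $\mathcal O_D=\mathcal O_U\otimes_AA\langle t\rangle$, where $U$ is a smooth lift and $A\langle t\rangle$ is a divided power polynomial algebra. Then $\mathcal R=\mathcal D_U\otimes_AA\langle t\rangle[\partial_t]$, and $\mathcal E$ corresponds to $\mathcal E_U\otimes_AA\langle t\rangle$. The Poincaré lemma gives
$$\mathcal Ext^i_{\mathcal R}(\mathcal E,\mathcal E'\otimes J)=\mathcal Ext^i_{\mathcal D_U}(\mathcal E_U,\mathcal E'_U\otimes J).$$
These sheaves commute with filtered colimits in $J$. They vanish for $i>4$, by the Spencer resolution and because $\mathcal E_U$ has projective dimension at most two over $\mathcal O_U$. If $J$ is finite and killed by $p$, they are coherent over the Frobenius twist of $\mathbb P_{A/p}$, whose functions act horizontally on $\mathcal E'\otimes J$.

By properness and dévissage along powers of $p$, the global Ext groups are finite when $J$ is finite. They vanish outside degrees $0,\dots,6$ and commute with filtered colimits. Resolving $J$ by free modules now gives
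$$P(\mathcal E,\mathcal E')\otimes^{\mathbf L}J=R\operatorname{Hom}_{\mathcal R}(\mathcal E,\mathcal E'\otimes J).$$
So $P(\mathcal E,\mathcal E')$ has finite cohomology modules and finite Tor-amplitude, and is perfect. This proves (1).

Part (2) is the usual deformation theory of an $A$-flat module over an $A$-flat sheaf of algebras. A flat lift is an extension of $\mathcal E$ by $\mathcal E\otimes J$. It is therefore quasi-coherent and quasi-nilpotent, and is again a family. ∎

Let $\mathcal S_{\rm dR}$ be the stack over $\Lambda/p$ of semistable connections with Hilbert polynomial $rP_X$. Choose finitely many functions $h_i$ on $\mathbb A_X$ cutting out the zero section, and regard them as functions on $\mathcal S_{\rm dR}$.

For a $\Lambda/p^n$-algebra $A$, let $\mathcal S_n(A)$ be the groupoid of families whose reduction modulo $p$ lies in $\mathcal S_{\rm dR}$ and satisfies $\tilde h_i^{p^n}=0$ for all $i$. Here $\tilde h_i\in A$ is any lift of $h_i\in A/p$. Its $p^n$-th power does not depend on the lift.

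**Proposition 5.2.** *Each $\mathcal S_n$ is an algebraic stack of finite type over $\Lambda/p^n$ with affine diagonal.*

*Proof.* By Cayley–Hamilton, a connection with nilpotent $h_i$ is nilpotent. So $\mathcal S_n\otimes\mathbb F_p$ is the closed substack $\{h_i^{p^n}=0\}$ of $\mathcal S_{\rm dR}$. It is of finite type with affine diagonal. It thus suffices to show that $\mathcal S_n$ is algebraic and locally of finite type.

By [Ha, Theorem A], we must check the following: étale descent, limit preservation, patching along nilpotent thickenings, coherence of the automorphism, deformation and obstruction functors, and effectivity of formal objects.

On a finite affine cover, a family consists of flat finitely presented modules with nilpotent connection, together with gluing isomorphisms. The first three conditions follow from the corresponding facts for such modules.

For a square-zero extension $A'\to A$ of $\Lambda/p^n$-algebras with kernel $J$, the elements $\tilde h_i^{p^n}\in J$ depend only on the family over $A$. The automorphism and deformation functors are therefore $\operatorname{Ext}^0$ and $\operatorname{Ext}^1$, and obstructions lie in $\operatorname{Ext}^2\oplus\bigoplus_iJ$. These functors are coherent by Lemma 5.1.

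For effectivity, let $(A,\mathfrak m)$ be a complete noetherian local $\Lambda/p^n$-algebra. The functor $\mathcal S_n(A)\to\varprojlim\mathcal S_n(A/\mathfrak m^j)$ is fully faithful by Lemma 5.1. A formal object is effective modulo $p$, since $\mathcal S_n\otimes\mathbb F_p$ is algebraic. By induction we may assume that it is given modulo a square-zero ideal $J$ by a family $\mathcal E$.

Put $J_j=J/(J\cap\mathfrak m^j)$. Patching gives compatible lifts of $\mathcal E$ to the rings $A/(J\cap\mathfrak m^j)$. By Artin–Rees and Lemma 5.1,
$$\operatorname{Ext}^b(\mathcal E,\mathcal E\otimes J)=\varprojlim_j\operatorname{Ext}^b(\mathcal E,\mathcal E\otimes J_j),$$
and the terms on the right have finite length. The case $b=2$ gives a lift to $A$. The case $b=1$ lets us choose it to induce the given isomorphism classes. The Mittag-Leffler property for $b=0$ lets us choose the isomorphisms compatibly. Finally, $\tilde h_i^{p^n}=0$ holds in $A$ because it holds modulo every $\mathfrak m^j$. ∎

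The inclusions $\mathcal S_n\subset\mathcal S_{n+1}$ are nilpotent thickenings, defined by $(p^n,\tilde h_i^{p^n})$. A smooth affine cover of $\mathcal S_1$ lifts successively to smooth affine covers of all $\mathcal S_n$ [St, Tag 0CKI]. In the limit we obtain a smooth cover
$$\operatorname{Spf}B\to\mathcal S=\varinjlim\mathcal S_n,$$
where $B$ is noetherian with ideal of definition $(p,\tilde h)$. Its Čech nerve is $\operatorname{Spf}B^\bullet$, with $B^0=B$ and with smooth adic face maps.

The limit of the complexes in Lemma 5.1 is a perfect complex $P_B$ over $B$. At each point of $\operatorname{Spf}B$ with values in a complete discrete valuation ring of mixed characteristic, it computes the cohomology of the corresponding crystal.

### 5.2. Restriction to a curve has closed image

Now let $k=\mathbb F_q$ and $\Lambda=W$. After a finite extension of $k$, we can choose a smooth curve $C\subset X$ with a rational point, cut out by a form of degree at least three, such that
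$$\text{the restriction map }\mathbb A_X\to\mathbb A_C\text{ is injective.} \tag{5.1}$$
Indeed, a nonzero element of $\mathbb A_X$ is nonzero on the Frobenius pullback of a general tangent vector. Since $\mathbb A_X$ is finite-dimensional, finitely many tangent vectors at distinct points detect all its nonzero elements. By Bertini's theorem, there is a smooth hypersurface section of large degree tangent to these vectors.

Use the notation of §3 for $C$, and pull the functions $\eta_i$ back to $\mathbb A_X$. By (5.1), $(p,\tilde\eta)$ is an ideal of definition of each $B^j$. Let $Y^j$ be the affinoid generic fibre of $(B^j)^\circ$. Each point $y\in Y^j(\overline K)$ gives an isocrystal $E_y$ on $X$.

**Proposition 5.3.** *Let $\mathcal P$ be a property of rank $r$ isocrystals on $X$, invariant under isomorphism and change of coefficients. Suppose that the points of $Y^0$ with this property form a union of connected components. Then*
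$$Z_{\mathcal P}=\{[E|_C]:E\text{ has }\mathcal P\}\cap M^\circ$$
*is a closed analytic subset of $M^\circ$.*

*Proof.* Restrict the universal family over $B^j$ to $C$. Locally on a lift of $X$, this is restriction to a relative Cartier divisor. It preserves flatness because the fibres of the family are torsion-free. By Grothendieck's existence theorem we get a flat family of coherent connections on $\mathcal C_{B^j}$. It is locally free after inverting $p$.

By Lemma 3.1 and functoriality of the $p$-curvature, the classifying maps give compatible morphisms $f:Y^j\to M^\circ$ with
$$\tilde\eta_i(f(y))\equiv\tilde\eta_i(y)\pmod p. \tag{5.2}$$
Conversely, suppose $[E|_C]\in M^\circ$. The lattice of Lemma 4.3 lifts to a point of $\operatorname{Spf}B$ after a finite extension. By Lemma 3.1 it satisfies $\eta\equiv0\pmod\varpi$, so it gives a point of $Y^0$. Thus $Z_{\mathcal P}=f(Y^0_{\mathcal P})$, where the subscript denotes the locus with property $\mathcal P$.

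Let $\operatorname{Spf}R\subset\mathfrak M^\circ$ be an affine open. The graph of $f|_{Y^j_{\mathcal P}}$ cuts out a closed subspace of $Y^j\times\operatorname{Sp}R[1/p]$. Let $\Gamma^j$ be the corresponding $O$-flat quotient of $(B^j)^\circ\widehat\otimes_OR$. Flat closure commutes with flat base change, so the cosimplicial $R$-algebra $\Gamma^\bullet$ is cartesian over $B^\bullet$.

*Claim. Every $H^b(\Gamma^\bullet)$ is a finite $R$-module.*

Put $\overline R=R/\varpi$ and $\mathcal N=\{\eta=0\}\subset\mathcal S_{\rm dR}$. By descent, $\Gamma^\bullet/\varpi$ presents a closed substack
$$\mathcal G\subset\mathcal N\times\mathbb A^s\times\operatorname{Spec}\overline R.$$
Let $u_i$ be the coordinates on $\mathbb A^s$, and let $u_i'\in\overline R$ be the classes of $\tilde\eta_i/\varpi$. Every closed point of $\operatorname{Spec}\Gamma^0/\varpi$ is the reduction of a point of the graph. By (5.2) and $\varpi^2=p$, the function $u_i-u_i'$ vanishes at all these points, so it is nilpotent. Hence $\mathcal G$ is finite over $\mathcal N\times\operatorname{Spec}\overline R$.

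By (I), the GIT quotient of $\mathcal N$ is projective. By (II), the higher direct images of $\mathcal O_{\mathcal G}$ on the product of this quotient with $\operatorname{Spec}\overline R$ are coherent. So $H^b(\Gamma^\bullet/\varpi)=H^b(\mathcal G,\mathcal O)$ is finite over $\overline R$.

The module $H^b(\Gamma^\bullet)$ is derived $\varpi$-complete, and its reduction modulo $\varpi$ embeds in $H^b(\Gamma^\bullet/\varpi)$. The derived Nakayama lemma proves the claim.

It now suffices to show that $Z_{\mathcal P}\cap\operatorname{Sp}R[1/p]$ is the support of the finite $R[1/p]$-module $H^0(\Gamma^\bullet)[1/p]$.

If $z=f(y)$ with $y\in Y^0_{\mathcal P}$, then evaluation at $y$ is an $R$-algebra map from $H^0(\Gamma^\bullet)$ to a field over $z$. So $z$ lies in the support.

Suppose instead that $z$ is not in the image. Choose generators of its maximal ideal. By the Nullstellensatz, they generate the unit ideal in every $\Gamma^j[1/p]$. Their Koszul complex with coefficients in $\Gamma^\bullet[1/p]$ is therefore acyclic. Localize at $z$ and remove the generators one at a time. The claim and Nakayama's lemma show that $\Gamma^\bullet[1/p]_z$ is acyclic. So $z$ is not in the support. ∎

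## 6. Proof of Theorem A

The hypothesis on $\pi_1^{\text{ét}}$ holds in every rank at most $r$, and it passes to quotient groups. In rank one it gives $H^1_{\text{ét}}(X,\mathbb Q_\ell)=0$. Hence the Picard variety is trivial and $H^1_{\rm crys}(X/W)\otimes\mathbb Q=0$. So on any smooth projective variety whose geometric fundamental group satisfies the hypothesis,
$$\text{an extension of constant isocrystals is constant.} \tag{6.1}$$

### Step 1. Reduction to surfaces

If $\dim X\le1$, replace $X$ by its product with a projective space. If $\dim X\ge3$, cut $X$ by general cubics to obtain a smooth surface $X'$ and a smooth curve $C\subset X'$. Grothendieck's Lefschetz theorem gives $\pi_1^{\text{ét}}(X')=\pi_1^{\text{ét}}(X)$. By Lemma 4.2, an isocrystal on $X$ that is constant on $X'$, and hence on $C$, is constant. So we may assume that $X$ is a surface.

Suppose that $X$ has a nonconstant isocrystal of rank at most $r$. By (6.1), some irreducible subquotient $E$ is nonconstant. Then $E\neq0$ and $H^0(E)=0$.

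### Step 2. Reduction to a finite field

Spread $X$ out over a smooth $\mathbb F_p$-subalgebra of $k$. Let $\Lambda$ be a $p$-adically complete smooth lift of this algebra, and lift its inclusion in $k$ to a map $\Lambda\to W(k)$. Apply §5.1 with the rank of $E$.

By Lemma 4.3, $E$ comes from a continuous map $\beta:B\to W(k)$. By semicontinuity for $P_B$, there is $f\in B$ with $\beta(f)\ne0$ such that $H^0(P_B\otimes^{\mathbf L}\kappa)=0$ at every field-valued point where $f\neq0$. We will find a continuous map $\beta':B\to W(\mathbb F_q)$ with $\beta'(f)\ne0$.

Since $\beta(\tilde h_i)\in pW(k)$, the map $\beta$ factors through the $p$-adic completion of $B[v_i]/(pv_i-\tilde h_i)$. This ring is topologically of finite type over $\mathbb Z_p$. Write its image in $W(k)$ as $\mathbb Z_p\langle t_1,\dots,t_N\rangle/\mathfrak p$, where the brackets now denote restricted power series.

By generic smoothness in characteristic zero, there are $g_1,\dots,g_c\in\mathfrak p$, a $c\times c$ minor $\Delta\notin\mathfrak p$ of their Jacobian matrix, and $w\notin\mathfrak p$ with $w\mathfrak p\subset(g_1,\dots,g_c)$. Represent $f$ by a power series, and let $e$ be the valuation of $\beta(fw\Delta)$. Consider the conditions
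$$g_i(t)\equiv0\pmod{p^{2e+1}},\qquad (fw\Delta)(t)\not\equiv0\pmod{p^{e+1}}.$$
In the Witt coordinates of $t\in W_{2e+1}^N$, they define a constructible set over $\mathbb F_p$. This set has a $k$-point, so it has a point over some $\mathbb F_q$.

By Hensel's lemma, there is a common zero of the $g_i$ in $W(\mathbb F_q)^N$ congruent to this point modulo $p^{e+1}$. At that zero $fw\ne0$, so all of $\mathfrak p$ vanishes there. This gives $\beta'$.

We obtain a nonzero isocrystal of rank at most $r$, with $H^0=0$, on a fibre of our family over $\mathbb F_q$. Specialization of geometric fundamental groups is surjective, so this fibre satisfies the hypothesis. From now on, $X$ denotes this surface over $\mathbb F_q$.

### Step 3. Construction of an $F$-isocrystal

Enlarge $\mathbb F_q$ and choose $C$ as in §5.2. Decrease $r$ to the least rank of a nonconstant $L$-isocrystal on $X$, where $L$ ranges over all finite extensions of $K$. By (6.1), every $L$-isocrystal of rank $r$ is either constant, or absolutely irreducible with $H^0=0$.

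Both alternatives define Zariski open subsets of $Y^0$. For the second, this is semicontinuity for $P_B$. At a constant point we have $H^1=0$, so $H^0$ has constant dimension $r$ nearby, by cohomology and base change. Hence the property of being nonconstant satisfies the hypothesis of Proposition 5.3, and
$$Z=\{[E|_C]:E\text{ nonconstant of rank }r\}\cap M^\circ$$
is a closed analytic subset of $M^\circ$.

By Lemma 4.1, the Frobenius pullback of a nonconstant isocrystal is nonconstant. Together with (3.1), this shows that $Z$ is nonempty and that $F(Z)\subset Z$. Theorem 3.3 gives a nonconstant $L$-isocrystal $E$ of rank $r$ and an integer $n\geq1$ with
$$[F^{n*}E|_C]=[E|_C].$$
By Lemma 4.2, $E|_C$ is absolutely irreducible. So $F^{n*}E|_C\cong E|_C$, after enlarging $L$ if necessary. Applying Lemma 4.2 again gives $F^{n*}E\cong E$ on $X$.

### Step 4. The contradiction

Replace $n$ by a multiple and $L$ by an unramified extension, so that $L$ has residue field $\mathbb F_{q^n}$. Then $E$ is an absolutely irreducible $F$-isocrystal on $X_{\mathbb F_{q^n}}$ with coefficients in $L$.

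By (IV), a constant twist of $E$ has an irreducible $\ell$-adic companion of rank $r$. By hypothesis this companion is trivial on the geometric fundamental group. So it has rank one and comes from a character of the Galois group of $\mathbb F_{q^n}$.

Thus $E$ has the same Frobenius characteristic polynomials as a constant $F$-isocrystal of rank one. By (IV), $E$ is constant. This contradiction proves Theorem A. ∎
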